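\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{theo}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{defn}{Definition}[section]
\newtheorem{exam}{Example}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{conj}{Conjecture}

\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\KK}{\mathbb K}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\ed}{{\rm ed}}
\newcommand{\lk}{{\rm lk}}
\newcommand{\ve}{\varepsilon}
\newenvironment{pf}{\noindent{\bf Proof.}}{\hfill$\Box$\bigskip}

\begin{document}

\title{\Large\bf Lower bound theorem for essential pseudomanifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\vspace{-14mm}
\hrule
\medskip

\noindent{\bf Abstract}

{\small In this paper we improve the lower bound theorem by a term of size
$e^{c\sqrt d}$ for all essential normal $d$-pseudomanifolds, and for those in
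which a product of cohomology classes of bounded degree is non-zero in degree
$d$. This applies to all aspherical manifolds, all symplectic manifolds and all
projective spaces. The proof shows that a map from an $n$-vertex complex to a
space with no homotopy above a fixed degree factors, up to homotopy, through a
complex of dimension $O(\log^2 n)$. We also triangulate $\RR P^{d}$ and
$\CC P^{d}$ with $e^{O(\sqrt d)}$ vertices. Hence the vertex-minimal
triangulations of both spaces have $e^{\Theta(\sqrt d)}$ vertices.}

\bigskip
\hrule

\section{Introduction}

How many faces does the topology of a space force on its triangulations? The
lower bound theorem (LBT) of Barnette, Kalai and Tay \cite{ka,ta} gives the
answer when nothing is assumed about the topology. Its basic case says that the
number
$$
g_2(X)=f_1(X)-(d+1)f_0(X)+\binom{d+2}{2}
$$
is non-negative for every normal $d$-pseudomanifold $X$. Bagchi and Datta
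\cite{bd} gave a combinatorial proof, and conjectured that
$g_2\geq\binom{d+2}{2}$ for non-simply connected manifolds. After work of Novik
and Swartz \cite{ns} and Murai \cite{mu}, this was settled by Murai and Novik
\cite{mn}, who showed that each generator needed for the fundamental group
contributes $\binom{d+2}{2}$ to $g_2$.

That bound is attained by a sphere bundle over the circle, whose topology is
essentially one-dimensional. One expects far more from a manifold whose topology
fills all $d$ dimensions. The classical test cases are the projective spaces.
Arnoux and Marin \cite{am} proved quadratic lower bounds for the number of
vertices of $\RR P^{d}$ and $\CC P^{d}$. Quadratic bounds were later obtained in
terms of cup length \cite{gmp}, and for spaces which are essential in the sense
of Gromov \cite{ak}. In the other direction, K\"uhnel \cite{ku} triangulated
$\RR P^d$ with $2^{d+1}-1$ vertices, and Adiprasito, Avvakumov and Karasev
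\cite{aak} reduced this to $e^{O(\sqrt d\log d)}$. For $\CC P^d$, the
constructions known to us are at least exponential in $d$, and the lower bounds
known to us are polynomial.

The closest earlier work is a recent preprint of Frick et al.\ \cite{fr}. It gives
a superpolynomial lower bound for $\RR P^d$ by way of a topological
Figiel--Lindenstrauss--Milman inequality. We quote it from memory: the bound is
$e^{c\sqrt d}$, the inequality concerns complexes with a free involution, and
the proof controls Morse indices by a trace estimate for a Hessian. We use this
last idea in Section 4. We claim no novelty for it, nor for the lower bound on
the number of vertices of $\RR P^d$.

Here we show that the phenomenon needs neither an involution nor a fundamental
group. Suppose that a complex $X$ with $n$ vertices is mapped to a space whose
homotopy groups vanish above degree $q$. Then the map can be deformed into the
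skeleton of dimension $C_q\log^2 n$, where $C_q$ depends only on $q$. (This is
Theorem \ref{T1} in Section 4.) So $e^{c\sqrt d}$ vertices are needed for every
closed aspherical $d$-manifold and every closed symplectic $d$-manifold. For
normal pseudomanifolds we go further and replace $n$ by $(2d+4)g_2(X)$.
Therefore, for these spaces, every inequality of the LBT improves by
$e^{c\sqrt d}$ when $d$ is large, however many vertices the triangulation has.
This is Theorem \ref{T2}, our main result.

The exponent $\sqrt d$ is the right one. In Theorem \ref{T3} we triangulate
$\RR P^d$ and $\CC P^d$ with $e^{O(\sqrt d)}$ vertices. In the real case this
removes the logarithm from the bound of \cite{aak}. In the complex case, as far
as we know, both the superpolynomial lower bound and the subexponential upper
bound are new. Our constants are poor, so these results describe the growth with
$d$ and do not improve the known bounds in small dimensions.

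The paper is arranged as follows. Section 2 fixes the terminology and lists the
results we quote. In Section 3 we enlarge $X$ to the set of probability
distributions whose random samples are almost always faces of $X$, and show that
this loses no low-dimensional homotopical information. In Section 4 we use Morse
theory to compress $X$ inside the larger set. In Section 5 we bound the number of
vertices with non-stacked links and show that only these vertices matter. The
LBT for essential pseudomanifolds follows in Section 6. Section 7 contains the
constructions, and Section 8 some conjectures.

\section{Preliminaries}

All simplicial complexes are finite, and logarithms are natural. We follow the
notation of \cite{bd}. Thus $f_j(X)$ is the number of $j$-faces of $X$, $G(X)$ is
its edge graph, and $X[W]$ is the subcomplex induced on the vertex set $W$. The
geometric carrier $|X|$ is the set of probability distributions on the vertices
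whose supports are faces. We say that $X$ triangulates $M$ if $|X|$ is
homeomorphic to $M$.

A pure $d$-dimensional complex is a {\em normal pseudomanifold} if each
$(d-1)$-face lies in exactly two facets and each face of dimension at most $d-2$
(including the empty face) has a connected link. Triangulations of closed
connected manifolds are examples. A {\em stacked $d$-sphere} is obtained from the
boundary of a $(d+1)$-simplex by repeatedly starring a new vertex in a facet. If
it has $n$ vertices, its number of $j$-faces is
$$
\varphi_j(n,d)=\left\{\begin{array}{ll}
\binom{d+1}{j}n-j\binom{d+2}{j+1}, & \mbox{if } 1\leq j<d,\\[1mm]
dn-(d+2)(d-1), & \mbox{if } j=d.
\end{array}\right.
$$

We need the LBT in the following form.

\begin{prop}\label{P-LBT}
Let $X$ be a normal pseudomanifold of dimension $d\geq 3$. Then $g_2(X)\geq 0$,
with equality only if $X$ is a stacked sphere. Moreover,
$f_j(X)\geq\varphi_j(f_0(X),d)+g_2(X)$ for $1\leq j\leq d$.
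\end{prop}

\begin{pf}
The first statement is contained in \cite[Theorem 3]{bd}. The
McMullen--Perles--Walkup reduction, as carried out in the proof of that theorem,
bounds $f_j-\varphi_j$ from below by $\frac{2}{j+1}\binom{d}{j-1}g_2$ for $j<d$,
and by $\frac{2(d-1)}{d+1}g_2$ for $j=d$. These coefficients are at least 1.
\end{pf}

Place the vertices of a graph at points $p_v\in\RR^k$ whose coordinates are
algebraically independent over $\QQ$. A {\em stress} is a real function $\omega$
on the edges such that $\sum_u\omega_{uv}(p_u-p_v)=0$ for each vertex $v$. If the
graph has $n\geq k+1$ vertices and $e$ edges, then its stresses form a space of
dimension at least $e-kn+\binom{k+1}{2}$. The graph is {\em generically
$k$-rigid} when equality holds. The next result is due to Kalai \cite{ka} and
Fogelsanger \cite{fo}.

\begin{prop}\label{P-rigid}
The edge graph of a normal pseudomanifold $X$ of dimension $d\geq 2$ is
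generically $(d+1)$-rigid. Thus its stresses in $\RR^{d+1}$ form a space of
dimension $g_2(X)$.
\end{prop}

Throughout, $q\geq 1$ is an integer. We call a connected CW complex $B$
{\em $q$-truncated} if $\pi_i(B)=0$ for all $i>q$, and we write $B^{(m)}$ for its
$m$-skeleton. Extending cell by cell gives the following standard facts.

\begin{lemma}\label{L-obs}
Let $B$ be $q$-truncated and let $P$ be a CW complex.
$(a)$ A map to $B$ from a subcomplex containing $P^{(q+1)}$ extends to $P$.
$(b)$ Two maps $P\to B$ which are homotopic on $P^{(q)}$ are homotopic.
\end{lemma}

\begin{defn}
{\rm The {\em $q$-essential dimension} $\ed_q(X)$ of a complex $X$ is the least
$m\geq 0$ such that every map from $|X|$ to a $q$-truncated complex $B$ is
homotopic to a map into $B^{(m)}$. We call $X$ {\em $q$-essential} if
$\ed_q(X)=\dim(X)$.}
\end{defn}

By cellular approximation, $\ed_q(X)\leq\dim(X)$. Clearly $\ed_q(X)$ depends only
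on the homotopy type of $|X|$.

\begin{exam}\label{E-ess}
{\rm (a) A closed manifold which is essential in the sense of Gromov \cite{gr1}
is 1-essential: take $B=K(\pi_1,1)$. This includes all closed aspherical
manifolds, real projective spaces and lens spaces.

(b) Let $R$ be a commutative ring. Suppose that $u_i\in H^{q_i}(X;R)$, where
$1\leq q_i\leq q$, and that $u_1\cdots u_k\neq 0$. This product is pulled back
from $B=\prod_i K(R,q_i)$. Hence $\ed_q(X)\geq q_1+\cdots+q_k$. In particular,
closed symplectic manifolds are 2-essential. These include complex projective
spaces and all smooth complex projective varieties. Products of 2-spheres are
2-essential, and quaternionic projective spaces are 4-essential.}
\end{exam}

\section{Approximate faces}

In this section and the next, $X$ is a complex on the vertex set
$\{1,\dots,n\}$ with $n\geq 2$. Let $\Delta$ be the simplex of all probability
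distributions on this set, so that $|X|\subseteq\Delta$. Put
$$
r=q+2,\qquad k=r^r,\qquad \ve_i=(4k)^{i-r}\quad(0\leq i\leq r).
$$

\begin{defn}
{\rm Let $a=(a_1,\dots,a_i)$ be a sequence of vertices, with $0\leq i\leq r$ and
with repetitions allowed. For $\lambda\in\Delta$, let $D(a;\lambda)$ be the
probability that $\{a_1,\dots,a_i,v_{i+1},\dots,v_r\}$ is not a face of $X$, where
the $v_j$ are drawn independently from $\lambda$. When $a$ is empty we write
$D(\lambda)$, and call it the {\em defect} of $\lambda$.}
\end{defn}

The defect vanishes on $|X|$. If $D(a;\lambda)<1$, then the terms of $a$ form a
face. For $i<r$ we have
\begin{equation}\label{eq-avg}
D(a;\lambda)=\sum_v\lambda_v\,D(a,v;\lambda).
\end{equation}
Polynomials such as $D$ go back to Motzkin and Straus \cite{ms}. The proof of the
next lemma is a version of the method of random cones (cf.\ \cite{gr2}).

\begin{lemma}\label{L-round}
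Let $Y_0=\{\lambda\in\Delta: D(\lambda)\leq\ve_0/2\}$, and let $f$ be a map from
$|X|$ to a $q$-truncated complex $B$. Then there is a map $h\colon Y_0\to B$ whose
restriction to $|X|$ is homotopic to $f$.
\end{lemma}

\begin{pf}
Take an iterated barycentric subdivision of $\Delta$ so fine that each of the
finitely many polynomials $D(a;\cdot)$ varies by less than $\ve_0/2$ on each
simplex. Let $Y$ consist of the simplices on which $D<\ve_0$ everywhere. Then $Y$
is a subcomplex whose carrier contains $Y_0$. It contains a subdivision $X'$ of
$X$. Write $\lambda_\tau$ for the barycentre of a simplex $\tau$ of $Y$.

For each non-empty $\tau\in Y$ of dimension at most $q+1$, we choose a vertex
$a(\tau)$ of $X$ in the support of $\lambda_\tau$ so that
\begin{equation}\label{eq-good}
D\bigl(a(\tau_1),\dots,a(\tau_i);\lambda_\tau\bigr)<\ve_i
\quad\mbox{for every chain}\quad
\emptyset\neq\tau_1\subsetneq\cdots\subsetneq\tau_i=\tau .
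\end{equation}
We do this in order of increasing dimension. Suppose that the choices have been
made for the proper faces of $\tau$. The chains in (\ref{eq-good}) correspond to
the ordered partitions of the vertex set of $\tau$. So there are at most $k$ of
them, and each has $i\leq r$.

Fix one such chain, and put $a=(a(\tau_1),\dots,a(\tau_{i-1}))$. Then
$D(a;\lambda_\tau)<2\ve_{i-1}$. For $i=1$ this holds because $\tau\in Y$. For
$i>1$ it follows from (\ref{eq-good}) for $\tau_{i-1}$ and the fineness of the
subdivision. Now draw $v$ from $\lambda_\tau$. By (\ref{eq-avg}) and Markov's
inequality, the probability that $D(a,v;\lambda_\tau)\geq\ve_i$ is less than
$2\ve_{i-1}/\ve_i=1/(2k)$. Hence, with positive probability, $v$ is suitable for
all the chains at once. We take such a $v$ as $a(\tau)$.

Since $\ve_i\leq 1$, condition (\ref{eq-good}) shows that $\tau\mapsto a(\tau)$ is
a simplicial map from the barycentric subdivision of the $(q+1)$-skeleton of $Y$
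to $X$. Call this map $g$. By Lemma \ref{L-obs}\,(a), $f\circ g$ extends to a map
$h\colon|Y|\to B$.

Let $\tau\in X'$ have dimension at most $q+1$. The support $\sigma$ of
$\lambda_\tau$ is a face of $X$, and the geometric simplex spanned by $\sigma$
contains both $\tau$ and $g(\tau)$. So, on the $(q+1)$-skeleton of $X'$, the
straight-line homotopy from the inclusion to $g$ stays in $|X|$. By Lemma
\ref{L-obs}\,(b), the restriction of $h$ to $|X|$ is homotopic to $f$.
\end{pf}

\section{Compressing a complex}

We keep the notation of Section 3, and put
$$
C_q=64\,r^4\,\ve_0^{-2}=64\,r^4\,(4r^r)^{2r}.
$$

\begin{lemma}\label{L-morse}
The inclusion $|X|\subseteq Y_0$ is homotopic in $Y_0$ to a map which factors
through a CW complex of dimension at most $C_q\log^2n$.
\end{lemma}

\begin{pf}
Let $\Delta^\circ$ be the interior of $\Delta$ and let $b$ be its barycentre. Put
$\iota_t(\lambda)=(1-t)\lambda+tb$. Choose $s\in(0,1)$ so small that
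$D\leq\ve_0/16$ on $\iota_t(|X|)$ for $0\leq t\leq s$. Then $\iota_s$ maps $|X|$
onto a compact subset of $\Delta^\circ$, and it is homotopic to the inclusion in
$Y_0$.

Put $\delta=\ve_0/(8\log n)$, and define $F\colon\Delta^\circ\to\RR$ by
$$
F(\lambda)=D(\lambda)+\delta\sum_v\lambda_v\log\lambda_v
-\eta\sum_v\log\lambda_v+\ell(\lambda).
$$
Here $\eta>0$ is so small that the third term is at most $\ve_0/16$ on
$\iota_s(|X|)$. The last term $\ell$ is a linear function with
$|\ell|\leq\ve_0/16$ on $\Delta$, chosen so that all the critical points of $F$
are non-degenerate. Such an $\ell$ exists by Sard's theorem.

The second term of $F$ lies between $-\ve_0/8$ and $0$. The third is positive and
tends to infinity at the boundary of $\Delta$. So the sublevel sets of $F$ are
compact. Fix a regular value $c$ with $3\ve_0/16<c<\ve_0/4$, and let
$Z=\{F\leq c\}$. On $\iota_s(|X|)$ we have $F\leq 3\ve_0/16$. On $Z$ we have
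$D\leq\ve_0/4+\ve_0/8+\ve_0/16<\ve_0/2$. Thus
$$
\iota_s(|X|)\subseteq Z\subseteq Y_0 .
$$
By \cite[Theorem 3.5]{mi}, $Z$ has the homotopy type of a CW complex with one
$m$-cell for each critical point of $F$ of index $m$ in $Z$. It remains to bound
the indices.

Regard $D$ as the homogeneous polynomial $\sum\lambda_{v_1}\cdots\lambda_{v_r}$,
where the sum is over the sequences whose terms do not form a face. For
$\lambda\in\Delta^\circ$ we have
$\partial_u\partial_vD(\lambda)=r(r-1)D(u,v;\lambda)$, which lies between $0$ and
$r^2$. Hence the symmetric matrix $M$ with entries
$M_{uv}=\sqrt{\lambda_u\lambda_v}\,\partial_u\partial_vD(\lambda)$ satisfies
$$
{\rm tr}(M^2)=\sum_{u,v}M_{uv}^2\leq r^4\sum_{u,v}\lambda_u\lambda_v=r^4 .
$$
Write a tangent vector $x$ at $\lambda$ as $x_v=\sqrt{\lambda_v}\,y_v$. Since the
third term of $F$ is convex, the Hessian of $F$ satisfies
$$
{\rm Hess}\,F(x,x)\geq y^{T}My+\delta\,y^{T}y .
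$$
If the Hessian is negative definite on an $m$-dimensional subspace, then $M$ has
at least $m$ eigenvalues below $-\delta$. So $m\delta^2\leq r^4$, that is,
$m\leq C_q\log^2n$.
\end{pf}

\begin{theo}\label{T1}
Every simplicial complex $X$ with $n\geq 1$ vertices satisfies
$$
\ed_q(X)\leq C_q\log^2n .
$$
In particular, a $q$-essential complex of dimension $d$ has at least
$e^{\sqrt{d/C_q}}$ vertices.
\end{theo}

\begin{pf}
The case $n=1$ is trivial. Let $n\geq 2$, and let $f$ map $|X|$ to a
$q$-truncated complex $B$. By Lemma \ref{L-round}, $f$ is homotopic to a composite
$|X|\subseteq Y_0\to B$. By Lemma \ref{L-morse}, it is therefore homotopic to a
map which factors through a CW complex of dimension at most $C_q\log^2n$. Now
apply cellular approximation.
\end{pf}

\begin{remark}
{\rm Theorem \ref{T1} does not assume that $X$ is a pseudomanifold, and the
dimension of $X$ does not enter. For instance, if $|X|$ is connected and
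aspherical, then $\pi_1(X)$ has cohomological dimension at most $C_1\log^2n$.
Also, in any $n$-vertex complex, a product of classes of positive degrees at most
$q$ vanishes once its total degree exceeds $C_q\log^2n$.}
\end{remark}

\section{Vertices with non-stacked links}

A lower bound on the number of vertices says nothing about $g_2$ by itself, since
starring a vertex in a facet leaves $g_2$ unchanged. We get around this by
discarding the vertices with stacked links. Such vertices play a similar part in
Swartz's finiteness theorem \cite{sw}. For a normal pseudomanifold $X$, let $S(X)$
be the set of vertices whose links are not stacked spheres.

\begin{lemma}\label{L-count}
If $X$ is a normal pseudomanifold of dimension $d\geq 4$, then
$\#S(X)\leq(2d+4)\,g_2(X)$.
\end{lemma}

\begin{pf}
Put $\gamma=g_2(X)$ and $S=S(X)$. Place the vertices of $X$ generically in
$\RR^{d+1}$. By Proposition \ref{P-rigid}, the stresses of $G(X)$ form a space of
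dimension $\gamma$.

We first show that, for $v\in S$, the edge graph of the star of $v$ has a stress
which is non-zero on some edge through $v$. Let $L=\lk_X(v)$. This is a normal
pseudomanifold of dimension $d-1\geq 3$, so $g_2(L)\geq 1$ by Proposition
\ref{P-LBT}. If we drop the last coordinate, the stresses of $G(L)$ form a space
of dimension $g_2(L)$, by Proposition \ref{P-rigid}. This space has a non-zero
element with entries in the field generated by the first $d$ coordinates of the
vertices. The last coordinates are algebraically independent over that field, so
this element is not a stress in $\RR^{d+1}$. Thus the stresses of $G(L)$ in
$\RR^{d+1}$ form a space of dimension less than $g_2(L)$. On the other hand, the
stresses of the star in $\RR^{d+1}$ form a space of dimension at least
$$
f_1(L)+f_0(L)-(d+1)(f_0(L)+1)+\binom{d+2}{2}=g_2(L).
$$
So one of them is not supported on $G(L)$, as claimed.

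If $v,v'\in S$ are distinct and non-adjacent, then no edge through $v'$ lies in
the star of $v$. So the stresses just found for pairwise non-adjacent vertices are
linearly independent. Hence an independent set of $G(X)$ inside $S$ has at most
$\gamma$ vertices.

We may assume that $s=\#S$ is positive. Let $S$ span $e$ edges. The stresses of
this subgraph form a space of dimension at least $e-(d+1)s$ and at most $\gamma$.
So $e\leq(d+1)s+\gamma$. By Tur\'an's theorem, $S$ contains an independent set of
size at least $s^2/(s+2e)$. Therefore
$$
s^2\leq\gamma(s+2e)\leq(2d+3)\gamma s+2\gamma^2,
$$
which fails if $s>(2d+4)\gamma$.
\end{pf}

The {\em clique complex} of a graph is the complex whose faces are its cliques.

\begin{lemma}\label{L-stacked}
Let $L$ be a stacked sphere of dimension $e\geq 2$.
$(a)$ Every clique of $G(L)$ of size at most $e$ is a face of $L$.
$(b)$ The clique complex of any induced subgraph of $G(L)$ has contractible
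components.
\end{lemma}

\begin{pf}
Both statements hold for the boundary of a simplex. Starring a vertex $x$ in a
facet $\sigma$ removes no face of size at most $e$. It changes the graph only by
joining $x$ to the clique $\sigma$. This gives (a) by induction. In an induced
subgraph containing $x$, the neighbours of $x$ form a clique. So $x$ is either
isolated, or can be deleted without changing the homotopy type of the clique
complex. This gives (b) by induction.
\end{pf}

\begin{defn}
{\rm For a complex $X$, let $\widehat X$ be the complex whose faces are the sets
$\sigma$ of vertices such that every subset of $\sigma$ of size at most $q+2$ is a
face of $X$. Thus $\widehat X$ contains $X$ and has the same $(q+1)$-skeleton.}
\end{defn}

\begin{lemma}\label{L-discard}
Let $X$ be a normal pseudomanifold of dimension $d\geq q+3$, and let $S=S(X)$.
Then $\ed_q(X)\leq\max\{1,\ed_q(\widehat X[S])\}$, where the last term is read as
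$0$ if $S$ is empty.
\end{lemma}

\begin{pf}
Let $m$ be the right hand side, and let $f$ map $|X|$ to a $q$-truncated complex
$B$. By Lemma \ref{L-obs}\,(a), we may extend $f$ to $|\widehat X|$. Its
restriction to $\widehat X[S]$ is homotopic to a map into $B^{(m)}$. We show that
this property passes from $\widehat X[W]$ to $\widehat X[W\cup\{v\}]$ whenever
$W\supseteq S$ and $v\notin W$. Adding the vertices one at a time then proves the
lemma.

The link $L=\lk_X(v)$ is a stacked $(d-1)$-sphere. We claim that the link of $v$
in $\widehat X$ is the clique complex of $G(L)$. Each face of that link is a
clique of $G(L)$, because $q+2\geq 3$. Conversely, let $\tau$ be a clique of
$G(L)$. Since $q+2\leq d-1$, Lemma \ref{L-stacked}\,(a) shows that every subset of
$\tau$ of size at most $q+2$ is a face of $L$. So $\tau\cup\{v\}\in\widehat X$.

It follows that $\widehat X[W\cup\{v\}]$ is obtained from $\widehat X[W]$ by
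attaching a cone $v*\Lambda$, where $\Lambda$ has contractible components by Lemma
\ref{L-stacked}\,(b). Let $\Lambda_0$ consist of one vertex from each component.
The subcomplex $\Lambda\cup(v*\Lambda_0)$ is contractible, so it is a strong
deformation retract of $v*\Lambda$. Thus $\widehat X[W\cup\{v\}]$ deformation
retracts onto the union of $\widehat X[W]$ and some cells of dimension at most 1.
By the homotopy extension property, we may assume that $f$ maps $\widehat X[W]$
into $B^{(m)}$. Since $m\geq 1$, the remaining cells can be pushed into $B^{(m)}$
as well.
\end{pf}

\section{LBT for essential pseudomanifolds}

We can now combine the last two sections.

\begin{theo}\label{T2}
Let $X$ be a normal pseudomanifold of dimension $d\geq q+3$, and suppose that
$m=\ed_q(X)\geq 2$. Then
$$
g_2(X)\geq\frac{e^{\sqrt{m/C_q}}}{2d+4},
$$
and the face-vector of $X$ satisfies
$$
f_j(X)\geq\varphi_j(f_0(X),d)+\frac{e^{\sqrt{m/C_q}}}{2d+4}
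\qquad\mbox{for } 1\leq j\leq d.
$$
In particular, these inequalities hold with $m=d$ whenever $X$ is $q$-essential.
\end{theo}

\begin{pf}
Let $S=S(X)$. Since $m\geq 2$, Lemma \ref{L-discard} shows that $S$ is non-empty
and that $m\leq\ed_q(\widehat X[S])$. Theorem \ref{T1}, applied to
$\widehat X[S]$, gives $\#S\geq e^{\sqrt{m/C_q}}$. The bound on $g_2(X)$ now
follows from Lemma \ref{L-count}. The bounds on $f_j(X)$ follow from Proposition
\ref{P-LBT}.
\end{pf}

\begin{remark}
{\rm By Example \ref{E-ess}, there is an absolute constant $c>0$ with the
following property. For all large $d$, every triangulation of a closed connected
$d$-manifold which is essential in Gromov's sense, or symplectic, or a
quaternionic projective space, has $g_2\geq e^{c\sqrt d}$. Some hypothesis beyond
a non-trivial fundamental group is needed: an elementary handle addition on a
stacked sphere \cite{bd} gives a non-simply connected manifold with
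$g_2=\binom{d+2}{2}$.}
\end{remark}

\section{Small triangulations of projective spaces}

Let $\KK$ be $\RR$ or $\CC$. We cover the projective space of $\KK^n$ by few closed
cells and take the nerve. A cell will record a set of $O(\sqrt n)$ non-zero
coordinates, together with their approximate relative phases. In the real case
this is the approach of \cite{aak} in dual form. Our sets of coordinates come from
the iterated products and free sums which show that the
Figiel--Lindenstrauss--Milman inequality is sharp \cite{flm}. The way we combine
them is suggested by the Minkowski sum of such a polytope with its polar (cf.\
\cite{fw}).

For a vector $x$ and a set $A$ of coordinates, put $x(A)=\sum_{i\in A}x_i$. We
write ${\bf 1}_A$ for the indicator vector of $A$.

\begin{lemma}\label{L-families}
Let $t$ be a power of $2$. There are families ${\cal A}$ and ${\cal B}$ of
$t$-subsets of $\{1,\dots,t^2\}$, each covering this set, with
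$\#{\cal A}\cdot\#{\cal B}\leq 2^{3t}$ and with the following properties.
\begin{enumerate}
\item[$(a)$] Any $A\in{\cal A}$ and $B\in{\cal B}$ have exactly one common element,
denoted by $i(A,B)$.
\item[$(b)$] Let $x\geq 0$ be a non-zero vector. If $A$ maximizes $x(A)$ in
${\cal A}$ and $B$ maximizes $x(B)$ in ${\cal B}$, then $x_{i(A,B)}>0$.
\end{enumerate}
\end{lemma}

\begin{pf}
Start with ${\cal A}={\cal B}=\{\{1\}\}$. Given a pair with properties (a) and
(b), take copies $({\cal A}_1,{\cal B}_1)$ and $({\cal A}_2,{\cal B}_2)$ on
disjoint ground sets, and form
$$
{\cal A}'={\cal B}_1\cup{\cal B}_2,\qquad
{\cal B}'=\{A_1\cup A_2: A_1\in{\cal A}_1,\ A_2\in{\cal A}_2\}.
$$
Both families cover the new ground set, and (a) clearly persists. A maximizer in
${\cal A}'$ is a maximizer in some ${\cal B}_k$, and $x$ is non-zero on the $k$-th
ground set. A maximizer in ${\cal B}'$ restricts there to a maximizer in
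${\cal A}_k$. So (b) persists.

Two such steps multiply the size of the ground set by 4 and the sizes of the
members by 2. They change $(\log_2\#{\cal A},\log_2\#{\cal B})$ from
$(\alpha,\beta)$ to $(2\alpha+1,2\beta+2)$. So, when the members have size $t$, we
have $\alpha=t-1$ and $\beta=2t-2$.
\end{pf}

Fix $n\geq 2$, and let $t$ be the least power of 2 with $t^2\geq n$. Thus
$t<2\sqrt n$.

\begin{lemma}\label{L-weights}
There is a family $U$ of at most $2^{5t}$ non-zero, non-negative vectors in
$\RR^n$, whose supports $S_u$ $(u\in U)$ have size at most $2t$ and cover
$\{1,\dots,n\}$, with the following properties. For a non-zero $x\geq 0$, let
$J(x)$ be the set of $u\in U$ which maximize $\langle u,x\rangle$.
\begin{enumerate}
\item[$(a)$] If $u\in J(x)$, then $x_i>0$ for all $i\in S_u$.
\item[$(b)$] If $u,u'\in J(x)$, then $S_u\cap S_{u'}\neq\emptyset$.
\item[$(c)$] Every non-empty subset of $J(x)$ equals $J(x')$ for some non-zero
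$x'\geq 0$.
\end{enumerate}
\end{lemma}

\begin{pf}
Take the families of Lemma \ref{L-families}, and extend vectors in $\RR^n$ by zeros
to $\RR^{t^2}$. By Lemma \ref{L-families}\,(b) and compactness, there is
$\rho\in(0,1)$ such that the following holds. If $x\geq 0$ has coordinate sum 1,
and $x(A)$ and $x(B)$ are within $\rho$ of their maxima over ${\cal A}$ and
${\cal B}$ respectively, then $x_{i(A,B)}>\rho$.

Index $U$ by the triples $(A,B,S)$, where $A\in{\cal A}$, $B\in{\cal B}$, and $S$
is a non-empty subset of $(A\cup B)\cap\{1,\dots,n\}$. There are at most
$2^{3t}\cdot 2^{2t}$ of them. The corresponding vector is
$$
u=c_u({\bf 1}_{A\cap S}+{\bf 1}_{B\cap S}).
$$
We choose the numbers $c_u\in(1-\rho/2,1)$ so that a triple with a larger set $S$
always gets a smaller number, and so that the numbers $1/c_u$ are linearly
independent over $\QQ$.

(a) The maximum of $\langle u,x\rangle$ is positive. So if $x_i=0$ for some
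$i\in S_u$, then $S_u\neq\{i\}$, and deleting $i$ from $S_u$ gives a larger value.

(b) Let $x$ have coordinate sum 1. Put
$\mu=\max_{\cal A}x(A)+\max_{\cal B}x(B)$, so that $\mu\leq 2$. The maximum of
$\langle u,x\rangle$ is at least $(1-\rho/2)\mu\geq\mu-\rho$. So a maximizer
$(A,B,S)$ satisfies
$$
x(A\cap S)+x(B\cap S)\geq\mu-\rho .
$$
Hence $x(A)$ and $x(B)$ are within $\rho$ of their maxima, and every
$i\in A\cup B$ with $x_i>\rho$ lies in $S$. If $(A',B',S')$ is another maximizer,
then $i=i(A,B')$ has $x_i>\rho$. So $i\in S\cap S'$.

(c) Scale $x$ so that the maximum is 1. Consider the integer vectors $u/c_u$ for
$u\in J(x)$, together with the unit vectors $e_i$ for which $x_i=0$. They are
linearly independent. Otherwise there would be a rational dependency, and pairing
it with $x$ would give a rational dependency among the numbers $1/c_u$. So we can
perturb $x$, keeping its zero coordinates, so that $\langle u,x\rangle$ stays
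equal to 1 on a prescribed subset of $J(x)$ and decreases on the rest.
\end{pf}

Next we subdivide the phases. For $u\in U$, the {\em phase} on $S_u$ of a vector
$z\in\KK^n$ with $z_i\neq 0$ for all $i\in S_u$ is the tuple
$(z_i/|z_i|)_{i\in S_u}$, taken up to a common unit factor. Let $T_u$ be the space
of these phases.

If $\KK=\RR$, then $T_u$ is a finite set, and we call its points the {\em tiles} of
$T_u$. There are at most $2^{2t}$ of them.

If $\KK=\CC$, write $z_i/|z_i|=e^{2\pi\sqrt{-1}\,\theta_i}$ and fix
$i_u\in S_u$. The differences $\theta_i-\theta_{i_u}$ identify $T_u$ with
$\RR^{k}/\ZZ^{k}$, where $k=\#S_u-1$. To each $g\in\frac{1}{32}\ZZ^k$ assign a
weight $w_{u,g}\in(0,2^{-10})$ which depends only on the class of $g$ modulo
$\ZZ^k$. We require the weights of all these classes, for all $u$, to be linearly
independent over $\QQ$ together with 1. For $y\in\RR^k$ put
$$
h_{u,g}(y)=\|y-g\|^2+w_{u,g}.
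$$
The points $y$ at which $h_{u,g}\leq h_{u,g'}$ for all $g'$ form a convex
polytope. On this polytope $|y_i-g_i|<1/32$ for every $i$, since otherwise moving
$g$ one step towards $y$ would decrease $\|y-g\|^2$ by at least $2^{-10}$. We call
the images of these polytopes the {\em tiles} of $T_u$. There are at most
$32^{2t}$ of them. On a tile, each difference $\theta_i-\theta_{i'}$ varies by
less than $1/8$.

\begin{defn}
{\rm For $z\in\KK^n$, put $|z|=(|z_1|,\dots,|z_n|)$. For $u\in U$ and a tile $P$ of
$T_u$, the {\em cell} $E_{u,P}$ is the set of points $[z]\in\KK P^{n-1}$ such that
$u\in J(|z|)$ and the phase of $z$ on $S_u$ lies in $P$.}
\end{defn}

The phase here is defined because of Lemma \ref{L-weights}\,(a). The cells are
closed and they cover $\KK P^{n-1}$.

\begin{lemma}\label{L-ball}
Let $I$ be a non-empty set of pairs $(u,P)$ whose cells have a non-empty
intersection $E_I$. Then $E_I$ is homeomorphic to a closed ball. The interior of
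this ball consists precisely of the points of $E_I$ which lie in no cell indexed
outside $I$.
\end{lemma}

\begin{pf}
Let $J$ be the set of all $u$ which occur in $I$, and let
$S=\bigcup_{u\in J}S_u$. Fix $u_0\in J$ and $i_0\in S_{u_0}$. Each point of $E_I$
has a unique representative $z$ with $\langle u_0,|z|\rangle=1$ and $z_{i_0}>0$.
All its coordinates in $S$ are non-zero. We describe $z$ by two pieces of data:
the vector $\bigl((|z_i|)_{i\in S},(z_i)_{i\notin S}\bigr)$, and the phases of the
coordinates in $S$. This gives a homeomorphism $E_I\cong Q\times\Theta$, where $Q$
and $\Theta$ are as follows.

The set $Q$ consists of the $y\in\RR_{\geq 0}^{S}\times\KK^{n-\#S}$ such that
$$
\langle u,|y|\rangle=1\quad(u\in J),\qquad
\langle u,|y|\rangle\leq 1\quad(u\notin J).
$$
The equations are affine, since they involve only coordinates in $S$. The
functions in the inequalities are convex, since $u\geq 0$. So $Q$ is compact and
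convex. By Lemma \ref{L-weights}\,(a), the coordinates in $S$ are positive on $Q$.
Hence a point of $Q$ at which all the inequalities are strict is in the relative
interior of $Q$. Such a point exists by Lemma \ref{L-weights}\,(c). A convex
function which is not constant on $Q$ cannot attain its maximum in the relative
interior. So the relative interior of $Q$ is exactly the set where $J(|y|)=J$.

The set $\Theta$ consists of the phases on $S$, normalized at $i_0$, whose
restriction to $S_u$ lies in $P$ for every $(u,P)\in I$. By Lemma
\ref{L-weights}\,(b), every $S_u$ with $u\in J$ meets $S_{u_0}$. So, if
$\KK=\RR$, then $\Theta$ is a single point, and it lies in no further tile.

Let $\KK=\CC$, and fix $\theta^0\in\Theta$. For $u\in J$ and $i\in S_u$, choose
$i'\in S_u\cap S_{u_0}$ and write
$$
\theta_i-\theta_{i_0}=(\theta_i-\theta_{i'})+(\theta_{i'}-\theta_{i_0}).
$$
This shows that each coordinate of a point of $\Theta$ differs from that of
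$\theta^0$ by less than $1/4$. Lift this open box to $\RR^{\#S-1}$. On the lifted
box, each $\theta_i-\theta_{i_u}$ differs from its value at $\theta^0$ by less
than $1/2$. So, for each $(u,P)\in I$, only one lift of $P$ is met. Thus $\Theta$
is a convex polytope. For each $u\in J$, it is defined by requiring the functions
$h_{u,g}$ of the lifted tiles from $I$ to be equal to each other and to be at most
all the other $h_{u,g'}$. (The differences of these functions are affine.)

We claim that all these inequalities are strict at some point of $\Theta$. For
each $u\in J$, fix one lifted tile from $I$, with centre $g_u$. Consider the
differences $h_{u,g}-h_{u,g_u}$, with $u\in J$ and $g\neq g_u$, which vanish at
$\theta^0$. Their linear parts are rational, and their constant terms are
congruent to $w_{u,g}-w_{u,g_u}$ modulo $\QQ$. For a given $u$, the centres
involved are distinct modulo the integer lattice. A dependency among the linear
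parts would therefore give a rational dependency among the weights and 1. So the
linear parts are independent. Hence we can perturb $\theta^0$ so that the
differences belonging to $I$ stay zero and the others become positive. This
proves the claim. It follows that the relative interior of $\Theta$ is exactly the
set of its points which, for each $u\in J$, lie in no further tile of $T_u$.

Thus $Q\times\Theta$ is a compact convex set. A point of it is on the relative
boundary if and only if $J(|z|)\neq J$, or the point lies in a further tile for
some $u\in J$. This happens if and only if the point lies in a cell indexed
outside $I$.
\end{pf}

\begin{theo}\label{T3}
For $n\geq 2$, the space $\RR P^{n-1}$ has a triangulation with at most
$2^{14\sqrt n}$ vertices, and $\CC P^{n-1}$ has a triangulation with at most
$2^{30\sqrt n}$ vertices.
\end{theo}

\begin{pf}
Let $X$ be the nerve of the non-empty cells. Its non-empty faces are the sets $I$
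of Lemma \ref{L-ball}. By that lemma, the interiors of the balls $E_I$ partition
$\KK P^{n-1}$, and the boundary of $E_I$ is the union of the balls $E_{I'}$ with
$I'\supsetneq I$. So these balls form a regular CW decomposition of
$\KK P^{n-1}$, whose face poset is opposite to the poset of non-empty faces of
$X$. A regular CW complex is homeomorphic to the order complex of its face poset
(cf.\ \cite[Section 12]{bj}). Here that order complex is the barycentric
subdivision of $X$. Hence $X$ triangulates $\KK P^{n-1}$.

The number of cells is at most $2^{5t}\cdot 2^{2t}$ in the real case, and at most
$2^{5t}\cdot 32^{2t}$ in the complex case. Since $t<2\sqrt n$, the bounds follow.
\end{pf}

\begin{theo}\label{T4}
There are absolute constants $c,C>0$ such that the following holds for all large
$d$. If $M$ is $\RR P^d$ or $\CC P^d$, then both the least number of vertices and
the least value of $g_2$ among the triangulations of $M$ lie between
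$e^{c\sqrt d}$ and $e^{C\sqrt d}$.
\end{theo}

\begin{pf}
Both spaces are 2-essential by Example \ref{E-ess}\,(b). So the lower bounds
follow from Theorems \ref{T1} and \ref{T2}. The upper bounds follow from Theorem
\ref{T3}, since $g_2\leq f_1\leq f_0^2$.
\end{pf}

\begin{remark}
{\rm Thus Theorems \ref{T1} and \ref{T2} are best possible for essential manifolds,
up to the constant in the exponent. For $q=2$ this is so even among simply
connected manifolds. By starring vertices in facets, the value
$g_2=e^{O(\sqrt d)}$ is attained with any larger number of vertices.}
\end{remark}

\section{Some further conjectures}

Real projective space is essential because of torsion in its fundamental group,
and our construction makes heavy use of its symmetry. We do not know any
aspherical manifolds with comparably small triangulations. Theorem \ref{T2} gives
only $e^{c\sqrt d}$ for them, and we expect more.

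\begin{conj}
There is $c>0$ such that, for all large $d$, every triangulation of a closed
aspherical $d$-manifold satisfies $g_2\geq e^{cd}$.
\end{conj}

The constant $C_q$ grows like $e^{O(q^2\log q)}$. Almost all of this comes from
the repeated use of Markov's inequality in Lemma \ref{L-round}.

\begin{conj}
Theorem \ref{T1} holds with $C_q$ bounded by a polynomial in $q$.
\end{conj}

\begin{remark}
{\rm Our lower bounds apply to quaternionic projective spaces, but the
construction of Section 7 does not. The convexity of $\Theta$ in Lemma
\ref{L-ball} depends on the commutativity of the phases. We expect that Theorem
\ref{T4} nevertheless holds for these spaces. We also leave open the best
constants in Theorem \ref{T4}.}
\end{remark}

\end{document}
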